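\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assu}{Assumption}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\begin{document}
\title{The mean-field limit for the Vlasov--Poisson--Fokker--Planck system:\\ the sharp cut-off range and the limit without cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

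\begin{abstract}
We consider $N$ particles in $\RR^3$ with Brownian noise in the velocities and a Coulomb force of either sign, and we compare their trajectories with the mean-field trajectories on an arbitrary finite time interval. For every cut-off $N^{-\delta}$ with $\frac13\le\delta<1$, the maximal distance is at most $N^{-\lambda(\delta)+o(1)}$, up to a probability smaller than any power of $N$. The exponent $\lambda(\delta)>0$ is explicit and optimal, and the statement fails for $\delta\ge1$. Without any cut-off, the average distance is $N^{-1/2+o(1)}$ with probability tending to one, and this exponent is optimal too. In particular we derive the gravitational Vlasov--Poisson--Fokker--Planck (VPFP) equation from point masses. The noise strength may vanish like $N^{-1/12}$, which gives a derivation of the three-dimensional Vlasov--Poisson equation from the exact Coulomb force with vanishing noise. The proof decomposes the system into clusters of bounded size and decouples them by a change of measure.
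\end{abstract}

\section{Introduction}

Plasmas and star clusters consist of many particles that interact through an inverse-square force. When the particles also receive independent random kicks, their positions and velocities $z_i=(x_i,v_i)\in\RR^6$ are modeled by
\begin{equation}\label{IBM}
dx_i=v_i\,dt,\qquad dv_i=\frac1{N-1}\sum_{j\ne i}k(x_i-x_j)\,dt+\sqrt{2\sigma}\,dB_i,\qquad k(x)=a\frac{x}{|x|^3}.
\end{equation}
The force is electrostatic for $a>0$ and gravitational for $a<0$. For large $N$ one expects the particles to be almost independent, with a common density that solves the VPFP equation
\begin{equation}\label{VPFP}
\partial_tf+v\cdot\nabla_xf+(k*\rho)\cdot\nabla_vf=\sigma\Delta_vf,\qquad \rho=\int_{\RR^3}f\,dv .
\end{equation}

For Lipschitz forces this is classical \cite{BH,Dob,Szn}, and mild singularities were treated by Hauray and Jabin \cite{HJ}. The Coulomb force in $\RR^3$ was first handled with a cut-off at distance $N^{-\delta}$. For $\sigma=0$, Lazarovici and Pickl \cite{LP}, building on \cite{BP}, allowed $\delta<\frac13$. Gra\ss{} \cite{Gra} reached $\frac7{18}$, and Feistl-Held and Pickl \cite{FP} reached $\frac5{12}$. For $\sigma>0$, Carrillo, Choi and Salem \cite{CCS} allowed $\delta<\frac13$. Huang, Liu and Pickl \cite{HLP} used the noise to pass this threshold. For certain $\delta\in[\frac13,\frac{19}{54})$ they proved that all particles stay within $N^{-\lambda_2}$ of their mean-field trajectories, where $\lambda_2<\frac13$, with probability $1-N^{-\alpha}$ for any $\alpha$. Their theorem is the starting point of this paper. It was turned into $L^1$ convergence of marginals in \cite{CJPW}.

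Results without cut-off are more recent, and most of them rest on hierarchies of equations. Bresch, Jabin and Soler \cite{BJS} derived the repulsive VPFP equation in two dimensions for short times, and Feng and Wang \cite{FW} did so in three dimensions. For the repulsive three-dimensional problem, Jiang and Wu obtained convergence of the marginals in total variation, at any rate $N^{-b}$ with $b<\frac13$ for short times \cite{JW1} and with an exponent of order $e^{-c_TT}$ on any interval $[0,T]$ \cite{JW2}. These arguments use the positivity of the potential. The duality method \cite{BDJ,DJ} ignores the sign and covers the Coulomb force in two dimensions. Nam and Nguyen \cite{NN} extended it, with vanishing noise, to all forces in $\RR^3$ that are less singular than $|x|^{-2}$ by a power. See also \cite{HZZ} for forces in a kinetic Kato class. To our knowledge the attractive Coulomb force in $\RR^3$, and the Coulomb force in $\RR^3$ with vanishing noise, have not been treated without cut-off.

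We determine the exact range and rate in the theorem of \cite{HLP}, and we then remove the cut-off for both signs. Section \ref{intro1} introduces the particle system, Section \ref{intro2} the limit equation, and Section \ref{intro3} the results.

\subsection{Microscopic random particle system}\label{intro1}
Fix a radial probability density $\psi\in C^2(\RR^3)$ supported in the unit ball. Put $k^\eps=k*\eps^{-3}\psi(\cdot/\eps)$ for $\eps>0$, and $k^0=k$. The system with cut-off $\eps\ge0$ is
\begin{equation}\label{micro}
dx_i=v_i\,dt,\qquad dv_i=\frac1{N-1}\sum_{j\ne i}k^\eps(x_i-x_j)\,dt+\sqrt{2\sigma}\,dB_i .
\end{equation}
The initial data are i.i.d.\ with density $f_0$ and are independent of the standard Brownian motions $B_i$. For $\eps=0$ we take the maximal solution without collisions.

\subsection{Solutions of the Vlasov--Poisson--Fokker--Planck system}\label{intro2}
The mean-field trajectories $\bar z_i=(\bar x_i,\bar v_i)$ have the same initial data and the same noise as the particles:
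\begin{equation}\label{mean}
d\bar x_i=\bar v_i\,dt,\qquad d\bar v_i=E(t,\bar x_i)\,dt+\sqrt{2\sigma}\,dB_i,\qquad E(t,\cdot)=k^\eps*\rho_t .
\end{equation}
Here $\rho_t$ is the law of $\bar x_i(t)$. The law $f_t$ of $\bar z_i(t)$ solves \eqref{VPFP} with $k^\eps$ in place of $k$, and this is what we mean by a solution.

\begin{assu}\label{assum}
There is a constant $M\ge1$, independent of $N$, such that
\begin{enumerate}
\item $f_0\le Me^{-|v|^2/M}$ and $\iint e^{|v|^2/M}f_0\le M$;
\item \eqref{mean} has a solution on $[0,T]$ with $\|\rho_t\|_\infty\le M$ for all $t\le T$.
\end{enumerate}
\end{assu}

No derivative of $f_0$ is needed. For $\eps=0$ and $\sigma>0$, the second condition holds for every $T$ and both signs if $f_0$ satisfies the hypotheses of \cite{HLP}; see \cite{Bou,PS} and \cite[Section 1.2]{HLP}. For $\eps=\sigma=0$ it holds for every $T$ if $f_0\in C_c^1$ \cite{Pfa}. It then holds for nearby parameters by the following lemma, proved in Appendix \ref{appB}.

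\begin{lem}\label{pde}
Suppose that Assumption \ref{assum} holds for $\eps=0$ and $\sigma=\sigma_0\ge0$, with trajectories $\bar z_i^{\,0}$. Then it holds, with a larger $M$, for all sufficiently small $\eps>0$ and $|\sigma-\sigma_0|$. Moreover $\EE\max_{t\le T}|\bar z_1-\bar z_1^{\,0}|\to0$ as $\eps\downarrow0$ and $\sigma\to\sigma_0$.
\end{lem}

\subsection{Statement of the main results}\label{intro3}
Let
\[
e_i=\max_{t\in[0,T]}|z_i(t)-\bar z_i(t)|,
\]
with $e_i=\infty$ if the solution of \eqref{micro} does not exist on $[0,T]$. Define
\[
\lambda(\delta)=\begin{cases}
\frac12,&\frac13\le\delta\le\frac38,\\[2pt]
1-\frac{4\delta}3,&\frac38\le\delta\le\frac35,\\[2pt]
\frac{1-\delta}2,&\frac35\le\delta\le1,\\[2pt]
0,&1\le\delta\le\infty.
\end{cases}
\]
In all statements $a\ne0$ and $T>0$ are arbitrary, and Assumption \ref{assum} is in force.

\begin{thm}\label{thm1}
Fix $\sigma>0$ and $\delta\in[\frac13,1)$, and let $\eps=N^{-\delta}$. For all $\alpha,\gamma>0$ and all sufficiently large $N$,
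\[
\PP\Big(\max_ie_i\le N^{-\lambda(\delta)+\gamma}\Big)\ge1-N^{-\alpha}.
\]
\end{thm}

On the range of cut-offs of \cite{HLP}, this raises the exponent from less than $\frac13$ to almost $\frac12$. For smaller cut-offs a few particles can be strongly deflected, and we measure the average error instead.

\begin{thm}\label{thm2}
Let $0\le\eps\le N^{-1/3}$ and $N^{-1/12}\le\sigma\le M$. Suppose in addition that
\begin{equation}\label{decay}
f_0(x,v)\le M(1+|x|)^{-3-1/M}.
\end{equation}
Let $0<\kappa\le10^{-3}$ and $N\ge N_0(a,\psi,M,T,\kappa)$. With probability at least $1-N^{-\kappa/2}$, the solution of \eqref{micro} exists on $[0,T]$ and
\[
\frac1N\sum_{i=1}^Ne_i\le N^{-\frac12+20\kappa}.
\]
If $\eps\le N^{-1-\kappa}$, then on the same event all distances between particles exceed $N^{-1-\kappa}$ throughout $[0,T]$.
\end{thm}

\begin{cor}\label{cor}
Consider the system \eqref{IBM} without cut-off, and suppose \eqref{decay}.
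\begin{enumerate}[(i)]
\item Fix $\sigma>0$ and $m\ge1$. For large $N$, the laws of the paths $(z_1,\dots,z_m)$ and $(\bar z_1,\dots,\bar z_m)$ on $[0,T]$ differ by at most $N^{-c}$ in total variation, where $c>0$ is an absolute constant.
\item Suppose that Assumption \ref{assum} holds for $\eps=\sigma=0$, and let $\bar z_i^{\,0}$ be the characteristics of this solution $f$ of the Vlasov--Poisson equation. If $N^{-1/12}\le\sigma=\sigma_N\to0$, then $\frac1N\sum_i\max_{t\le T}|z_i-\bar z_i^{\,0}|\to0$ in probability. In particular the empirical measure at time $t$ converges weakly to $f_t$ in probability.
\end{enumerate}
\end{cor}

The exponents in both theorems are optimal.

\begin{thm}\label{thm3}
Fix $\sigma>0$ and $\delta\in[\frac13,\infty]$, and let $\eps=N^{-\delta}$, with $\eps=0$ for $\delta=\infty$. There is $c>0$ such that, for large $N$,
\[
\PP\Big(\frac1N\sum_ie_i\ge cN^{-1/2}\Big)\ge\frac12,\qquad
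\PP\Big(\max_ie_i\ge cN^{-\lambda(\delta)}\Big)\ge N^{-7}.
\]
\end{thm}

\begin{rmk}
The second bound shows that Theorem \ref{thm1}, as a statement for every $\alpha$, holds with no exponent larger than $\lambda(\delta)$, and with no positive exponent when $\delta\ge1$. We do not treat the Coulomb system without noise, which remains open, and we have not optimized the exponent $\frac1{12}$. For $a<0$ and fixed $N$ we do not claim that \eqref{IBM} has a global solution almost surely.
\end{rmk}

\textbf{Strategy of the proof.} Two particles at distance $\eps$ can stay that close for a time of order $\min\{\eps^{2/3},(N\eps^3)^{1/2}\}$ before the noise or their own force changes the configuration. The impulse exchanged during that time is $\min\{N^{-1}\eps^{-4/3},(N\eps)^{-1/2}\}$. Together with the sampling error $N^{-1/2}$, this explains $\lambda(\delta)$. The difficulty is to control such encounters for the true particles, at scales far below the distance to the mean-field trajectories.

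$\bullet$ We link two particles when the time integral of the square of their mutual force reaches a threshold. Linked particles form clusters. Inside a cluster we keep the exact dynamics, and for the counting estimates we use only that it preserves Lebesgue measure. This is why the sign of $a$ plays no role.

$\bullet$ As long as the force from outside a cluster is close to $E$ in $L^2(0,t)$, Girsanov's theorem makes any few clusters almost independent (Lemma \ref{transfer}). Each further particle in a cluster then costs a factor of about $N^{-1/5}$ (Lemma \ref{tree}). So the clusters have bounded size, and the true particles obey a law of large numbers at all scales. This in turn shows that the outside force stays close to $E$ (Proposition \ref{cluster}).

$\bullet$ Consistency and stability then bound the errors by the impulses exchanged by single pairs. We estimate these with the help of the noise in Section \ref{sec3}, and with a Morawetz inequality in Section \ref{sec4}.

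The scheme of consistency and stability, and the weight $\sqrt{\log N}$ in Gronwall's argument, come from \cite{BP,LP,HLP}. Particles with close encounters are singled out in \cite{Gra,FP}. Dynamical clusters go back to Sinai \cite{Sin}; see \cite{BGSS} for hard spheres. A Girsanov transform acting on a few particles only is used in \cite{JTT}, and the interaction inside a group is kept exactly in \cite{BJS}. Morawetz multipliers for kinetic equations are due to Lions and Perthame \cite{LPe}, and \cite{NN} applies them to the dual hierarchy.

\section{Preliminaries}
Throughout, $0\le\eps\le N^{-1/3}$, $N^{-1/12}\le\sigma\le M$, and $N$ is large. We write
\[
L=\log N,\qquad x_{ij}=x_i-x_j,\qquad \bar x_{ij}=\bar x_i-\bar x_j,\qquad \D(r)=\{2^{-n}:n\ge0,\ 2^{-n}\ge r\}.
\]
Constants $C,c$ may depend on $a,\psi,M,T$, on the parameters $\kappa,K$ introduced below, and on $\sigma,\delta$ when these are fixed. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability smaller than every power of $N^{-1}$. All such bounds are uniform in the labels and in the other deterministic parameters, so polynomially many of these events can be intersected. For example, w.o.p.\ $|\bar v_i(t)|\le L$ for all $i$ and all $t\le T$.

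\subsection{Local Lipschitz bound}
By Newton's theorem, $k^r(x)=k(x)\int_{|y|\le|x|/r}\psi$. Hence $k^r$ is odd, equals $k$ for $|x|\ge r$, and is of the form $-\nabla U^r$ with $U^r$ even and
\[
|U^r|\le C(|x|+r)^{-1},\qquad |k^r|\le C(|x|+r)^{-2},\qquad |\nabla k^r|\le C\ell_r,\qquad \ell_r(x):=(|x|+r)^{-3}.
\]

\begin{lem}\label{lip}
Let $0\le r'\le r\le\frac12$ with $r>0$, and let $\varrho\le M$ be a probability density on $\RR^3$. Then
\begin{gather}
|k^r(x)-k^r(y)|\le C|x-y|\,(\ell_r(x)+\ell_r(y)),\label{lip1}\\
|k^r(x)-k^r(y)|\le C|x-y|+C\sum_{s\in\D(r)}\min\{s^{-3}|x-y|,s^{-2}\}\big(\one_{|x|\le s}+\one_{|y|\le s}\big),\label{lip2}\\
\|k^{r'}*\varrho\|_\infty\le C,\qquad\|\ell_r*\varrho\|_\infty\le C|\log r|,\qquad\|(k^r-k^{r'})*\varrho\|_\infty\le Cr.\label{lip3}
\end{gather}
In particular $|E|\le C$ and $|E(t,x)-E(t,y)|\le C(r+|\log r|\,|x-y|)$.
\end{lem}
\begin{proof}
Let $|x|\le|y|$ and $d=|x|+r$. Use the bound on $\nabla k^r$ if $|x-y|\le d/2$, and the bound on $k^r$ otherwise. This gives $|k^r(x)-k^r(y)|\le C\min\{d^{-3}|x-y|,d^{-2}\}$, which implies \eqref{lip1} and \eqref{lip2}. For \eqref{lip3}, integrate in polar coordinates. The last claim follows by comparing $E$ with $k^{\max\{r,\eps\}}*\rho_t$.
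\end{proof}

\subsection{Change of measure and occupation times}

\begin{lem}\label{girs}
Let $B$ be a multidimensional Brownian motion, let $\xi$ be measurable at time $0$, and let $u$ be progressively measurable with $\int_0^T|u|^2dt\le\beta\sigma$. Put $W=B+(2\sigma)^{-1/2}\int_0^\cdot u\,dt$. For every functional $0\le Y\le1$ and every $y\ge\beta$,
\[
\EE\,Y(\xi,W)\le e^{y}\,\EE\,Y(\xi,B)+e^{-y^2/(4\beta)}.
\]
In particular, if $\beta\le C$, a property that holds w.o.p.\ for $(\xi,B)$ holds w.o.p.\ for $(\xi,W)$.
\end{lem}
\begin{proof}
Let $\mathcal M=(2\sigma)^{-1/2}\int u\cdot dB$, so that $\langle\mathcal M\rangle_T\le\beta/2$. Under the density $G=\exp(-\mathcal M_T-\frac12\langle\mathcal M\rangle_T)$, the pair $(\xi,W)$ has the original law of $(\xi,B)$. Also $\PP(G<e^{-y})\le\PP(\mathcal M_T>y/2)\le e^{-y^2/(4\beta)}$. For the last claim take $y=L^{3/4}$.
\end{proof}

\begin{lem}\label{occ}
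Let $N^{-2}\le s\le1$, and let $B$ be a Brownian motion in $\RR^3$.
\begin{enumerate}[(i)]
\item Let $dx=w\,dt$ and $dw=b\,dt+2\sqrt\sigma\,dB$ with $b$ adapted. Then w.o.p.
\[
\Big(\int_0^T\one_{|x|\le s}\,dt\Big)^2\le Cs\Big(L+\max_t|w|+\int_0^T|b|\,dt\Big)\int_0^T\frac{\one_{|x|\le s}}{|w|^2+s^2}\,dt .
\]
\item Fix $c>0$. Let $x(t)=c\int_0^tB\,dt'+y(t)$, where the continuous path $y$ is independent of $B$. Then w.o.p.\ $\int_0^T\one_{|x|\le s}\,dt\le L^2s^{2/3}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The function $\varphi=(|x|^2+s^2)^{1/2}$ is convex, with $|\nabla\varphi|\le1$ everywhere and $\nabla^2\varphi\ge(3s)^{-1}I$ on $\{|x|\le s\}$. We have
\[
d(\nabla\varphi\cdot w)=\nabla^2\varphi(w,w)\,dt+\nabla\varphi\cdot b\,dt+2\sqrt\sigma\,\nabla\varphi\cdot dB,
\]
and the martingale is bounded by $L$ w.o.p. Hence $\int(|w|^2+s^2)\one_{|x|\le s}\,dt\le Cs(L+\max|w|+\int|b|)$. Apply the Cauchy--Schwarz inequality.

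(ii) Condition on $y$. Given the past up to time $t$, the density of $x(t+t')$ is at most $Ct'^{-9/2}$. So the conditional expectation of the remaining occupation time is at most $\int_0^\infty\min\{1,Cs^3t'^{-9/2}\}\,dt'\le C_1s^{2/3}$. By iteration (Khasminskii's lemma), the $m$th moment of the occupation time is at most $m!\,(C_1s^{2/3})^m$. This gives an exponential tail on the scale $s^{2/3}$.
\end{proof}

\subsection{Clusters and the Law of Large Numbers}\label{secclus}
Fix $0<\kappa\le10^{-3}$ and an integer $K\ge2$, and set
\[
V=N^\kappa,\qquad\theta=N^{-1/5},\qquad\Lambda=N^{-1/22},\qquad q=N^{-6/5}V^4 .
\]
\emph{From here to the end of Section \ref{sec5}, the particles $z_i$ solve \eqref{micro} with the cut-off}
\[
\eps_*=\max\{\eps,N^{-1-\kappa}\},
\]
while $E$ and $\bar z_i$ are unchanged. Section \ref{nocut} shows that this modification is harmless. Write $F=k^{\eps_*}/(N-1)$. The corresponding pair potential is bounded by $CV$.

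For an interval $I$ let $c_{ij}(I)=\int_I|F(x_{ij})|^2dt$. We say that $i$ and $j$ are \emph{linked on $I$} if $c_{ij}(I)\ge\theta$. Put
\[
\chi_{ij}(t)=\one_{\{c_{ij}([0,t])\le\theta\}},\qquad g_i(t)=\sum_{j\ne i}\chi_{ij}(t)F(x_{ij}(t))-E(t,x_i(t)),
\]
and note that $\|\chi_{ij}F(x_{ij})\|_{L^2(0,T)}\le\sqrt\theta$. Let $\tau$ be the first time $t\le T$ at which one of the following happens:
\begin{enumerate}[(a)]
\item the graph of links on $[0,t]$ has a component with more than $K$ particles;
\item $|v_i(t)|\ge V$ for some $i$;
\item $\|g_i\|_{L^2(0,t)}\ge\Lambda$ for some $i$.
\end{enumerate}
Let $\A$ be the event that none of them happens on $[0,T]$, and put $\tau=T$ on $\A$. The initial speeds are at most $L$ w.o.p., and we tacitly restrict to that event. Then $\tau>0$, and all speeds are at most $V$ on $[0,\tau]$.

The \emph{clusters} are the components of the graph $\{c_{ij}([0,\tau])>\theta\}$. Each edge of this graph is a link before time $\tau$, so each cluster has at most $K$ elements. A particle is \emph{isolated} if it is alone in its cluster.

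For a set $A$ of labels, the \emph{$A$-system} is
\[
dx_i=v_i\,dt,\qquad dv_i=\Big(E(t,x_i)+\sum_{j\in A\setminus\{i\}}F(x_{ij})\Big)dt+\sqrt{2\sigma}\,dB_i,\qquad i\in A .
\]
Its drift is log-Lipschitz and divergence free. For each noise path it therefore generates a flow, forward and backward in time, that preserves Lebesgue measure. Let $\sQ^A_{t,Z}$ be the law of the solution on $[0,T]$ that passes through $Z$ at time $t$. The measure $\sM^A=\int\sQ^A_{t,Z}\,dZ$ does not depend on $t$. The law of the solution with i.i.d.\ initial data is
\begin{equation}\label{QM}
\sQ^A=\prod_{i\in A}f_0(z_i(0))\ \sM^A .
\end{equation}
In particular $\sQ^{\{i\}}$ is the law of $\bar z_i$, and $f_t\le M$.

\begin{lem}\label{transfer}
Let $A_1,\dots,A_m$ be disjoint deterministic sets of at most $2K$ labels each, with $m\le L^3$. There are processes $\widehat Z^1,\dots,\widehat Z^m$ on $[0,T]$ with the following properties.
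\begin{enumerate}[(i)]
\item If $A_p$ is a union of clusters, then $\widehat Z^p=(z_i)_{i\in A_p}$ on $[0,\tau]$.
\item For $0\le Y\le1$, $\ \EE\,Y(\widehat Z^1,\dots,\widehat Z^m)\le e\int Y\,d\sQ^{A_1}\cdots d\sQ^{A_m}+\exp(-N^{1/200})$.
\end{enumerate}
\end{lem}
\begin{proof}
For $i\in A_p$ let $u_i=\sum_{j\notin A_p}F(x_{ij})-E(t,x_i)$. Switch these drifts off at the time $\zeta_p$ when $\sum_{i\in A_p}\int_0^t|u_i|^2$ reaches $8K\Lambda^2$. Let $\widehat Z^p$ solve the $A_p$-system with the true initial data and with the noise $W_i=B_i+(2\sigma)^{-1/2}\int u_i$. By uniqueness it agrees with the true paths up to $\zeta_p$.

If $A_p$ is a union of clusters, then $u_i=g_i-\sum_{j\in A_p\setminus\{i\}}\chi_{ij}F(x_{ij})$ on $[0,\tau]$ before the switch. This has norm at most $\Lambda+2K\sqrt\theta<2\Lambda$ in $L^2(0,\tau)$, so $\zeta_p\ge\tau$. This proves (i). For (ii), apply Lemma \ref{girs} with $y=1$ and $\beta=8Km\Lambda^2/\sigma\le8KL^3N^{-1/132}$.
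\end{proof}

Thus, whatever holds w.o.p.\ for a bounded number of independent $A$-systems holds w.o.p.\ for all clusters up to time $\tau$. This follows by a union bound over the sets of labels.

The next two statements are the core of the paper. They are proved in Section \ref{sec5}, using only what precedes them. For $\emptyset\ne S_0\subset A$, let $\mC_t^A(S_0)$ be the set of paths for which there is a closed interval $I\ni t$ with two properties: all speeds are at most $V$ on $I$, and every particle of $A$ is connected to $S_0$ by links on $I$.

\begin{lem}\label{tree}
For $|A|\le2K$, $t\in[0,T]$ and every state $Z_{S_0}$ of the particles in $S_0$,
\[
\int\sQ^A_{t,Z}\big(\mC^A_t(S_0)\big)\,dZ_{A\setminus S_0}\le Cq^{|A\setminus S_0|}.
\]
\end{lem}

\begin{prop}\label{cluster}
\begin{enumerate}[(i)]
\item Let $N^{-2}\le s\le2$ and $h>0$, and let $\mu$ be a finite measure on $[0,T]$ with mass $|\mu|$. Then w.o.p., for all $i$,
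\begin{gather}
\sum_{j\ne i}\min\Big\{h,\int_{[0,\tau]}\one_{|x_{ij}|\le s}\,d\mu\Big\}\le C\big(Ns^3|\mu|+L^2h\big),\label{count}\\
\max_{t\le\tau}\#\{j:|x_{ij}(t)|\le s\}\le C(Ns^3+L^2),\qquad
\#\{j:\min_{t\le\tau}|x_{ij}(t)|\le s\}\le C(Ns^2V+L^2).\label{count2}
\end{gather}
The same bounds hold for $\bar x_{ij}$, with $T$ in place of $\tau$.
\item W.o.p.\ at most $CN^2q$ particles are not isolated.
\item Given $\alpha>0$, one can choose $K$ so that $\PP(\A^c)\le N^{-\alpha}$ for large $N$.
\end{enumerate}
\end{prop}

\section{Proof of Theorem \ref{thm1}}\label{sec3}
The first two subsections serve for both main theorems and do not require $\sigma$ to be fixed. Let
\[
s_0=\max\{\eps,N^{-1/2}\},\qquad F_0=\frac{k^{s_0}}{N-1},\qquad
J^s_{ij}=\frac1{Ns^2}\int_0^T\one_{|x_{ij}|\le s}\,dt .
\]
Define $\bar J^s_{ij}$ in the same way from $\bar x_{ij}$, and put
\[
\bar J_{ij}=\int_0^T|F_0(\bar x_{ij})|\,dt\le\frac CN+C\sum_{s\in\D(s_0)}\bar J^s_{ij}.
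\]

\subsection{Consistency}
Let $R_i=\max_{t\le T}\big|\int_0^t\big(\sum_{j\ne i}F_0(\bar x_{ij})-E(t',\bar x_i)\big)dt'\big|$.

\begin{prop}[Consistency]\label{cons}
For $s\in\D(s_0)$ we have $\EE(\bar J^s_{ij})^2\le CLN^{-2}$ and $\EE\bar J_{ij}^2\le CL^3N^{-2}$. For $h\ge N^{-1/2}$, w.o.p.
\[
R_i\le CL^3h+\sum_{j\ne i}\bar J_{ij}\one_{\bar J_{ij}>h}.
\]
\end{prop}
\begin{proof}
By Lemma \ref{occ}(i), w.o.p.
\[
(\bar J^s_{ij})^2\le CLN^{-2}s^{-3}\int_0^T|\bar v_i-\bar v_j|^{-2}\one_{|\bar x_{ij}|\le s}\,dt .
\]
Since $f_t\le M$, $\rho_t\le M$ and $|v|^{-2}$ is locally integrable, the conditional expectation of the integral given the path $\bar z_i$ is at most $Cs^3$. On the exceptional event $\bar J^s_{ij}\le T$, and by Markov's inequality its conditional probability is at most $N^{-2}$ w.o.p. This proves the two moment bounds, and shows that w.o.p.\ they also hold conditionally on $\bar z_i$.

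Given $\bar z_i$, the variables $\xi_j=\one_{\bar J_{ij}\le h}\int_0^tF_0(\bar x_{ij})\,dt'$ are i.i.d., bounded by $h$, and have variance at most $CL^3N^{-2}$. By Bernstein's inequality, their sum is w.o.p.\ within $CL^3h$ of its conditional mean. The truncation changes that mean by at most $Nh^{-1}\EE[\bar J_{ij}^2\mid\bar z_i]\le CL^3h$. Without truncation the mean is $\int_0^tk^{s_0}*\rho_{t'}(\bar x_i)\,dt'$, and $|k^{s_0}*\rho_t-E|\le CN^{-1/2}$. The integrand in $R_i$ is bounded by $CN$, so it suffices to apply this on a time grid of mesh $N^{-2}$.
\end{proof}

\subsection{Stability}
Let $A_i\ni i$ be arbitrary, possibly random, sets of labels. Define
\begin{align*}
S_i={}&R_i+\max_{t\le T}\Big|\int_0^t\sum_{j\in A_i\setminus\{i\}}\big(F(x_{ij})-F_0(\bar x_{ij})\big)dt'\Big|
+\sum_{j\notin A_i}\int_0^T|F-F_0|(x_{ij})\,dt\\
&+\sum_{j\notin A_i}\sum_{s\in\D(s_0)}\Big[\big(J^s_{ij}-sL^{-3}\big)_++\big(\bar J^s_{ij}-sL^{-3}\big)_+\Big].
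\end{align*}

\begin{prop}[Stability]\label{stab}
Let $\|y\|$ denote either $\max_i|y_i|$ or $\frac1N\sum_i|y_i|$. W.o.p., on the event $\A$,
\[
\|(e_i)\|\le\exp(C\sqrt L)\,\|(S_i)\| .
\]
\end{prop}
\begin{proof}
Divide $[0,T]$ into $\lceil L\rceil$ intervals $I_n=[t_{n-1},t_n]$ of length $\Delta$. Let $d_i^n$ and $u_i^n$ be the maxima of $|x_i-\bar x_i|$ and $|v_i-\bar v_i|$ on $[0,t_n]$. Up to terms contained in $S_i$, the difference $v_i-\bar v_i$ is the time integral of $\sum_{j\notin A_i}(F_0(x_{ij})-F_0(\bar x_{ij}))$. We estimate this by \eqref{lip2}.

Consider the term with the indicator $\one_{|x_{ij}|\le s}$. We use the first entry of the minimum until the time spent in $\{|x_{ij}|\le s\}$ reaches $h_s=Ns^3L^{-3}$, and the second entry afterwards. The later part contributes at most $C(J^s_{ij}-sL^{-3})_+$. Treat $\one_{|\bar x_{ij}|\le s}$ in the same way. We obtain
\[
u_i^n\le CS_i+C\sum_{m\le n}\sum_{j\ne i}\omega^m_{ij}(d_i^m+d_j^m),\qquad d_i^n\le\Delta\sum_{m\le n}u_i^m,
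\]
where
\[
\omega^m_{ij}=\frac\Delta N+\sum_{s\in\D(s_0)}\frac1{Ns^3}\Big(\min\Big\{h_s,\int_{I_m}\one_{|x_{ij}|\le s}\,dt\Big\}+\min\Big\{h_s,\int_{I_m}\one_{|\bar x_{ij}|\le s}\,dt\Big\}\Big).
\]
By \eqref{count}, each of the $O(L)$ scales contributes at most $C(\Delta+L^{-1})\le C\Delta$ to a row sum of $\omega^m$. This matrix is symmetric, so its operator norm is at most $CL\Delta$ in both norms. Hence $b_n=\|u^n\|+\sqrt L\,\|d^n\|$ satisfies
\[
b_n\le C\|S\|+C\sqrt L\,\Delta\sum_{m\le n}b_m .
\]
Since $C\sqrt L\,\Delta\le\frac12$, the discrete Gronwall inequality proves the claim.
\end{proof}

\subsection{Convergence and the proof of Theorem \ref{thm1}}
Now $\sigma$ and $\delta<1$ are fixed, so that $\eps_*=\eps$. Put $\eta=N^{-\lambda(\delta)}$ and $s_1=\max\{\eps,N^{-3/5}\}$. Then $N^{-1}s_1^{-4/3}\le\eta$. Let $A_i$ be the cluster of $i$.

\begin{lem}\label{impulse}
W.o.p., on the event $\A$, the following bounds hold for all $i\ne j$ and all $s\in\D(\eps)$:
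\begin{gather}
\bar J^s_{ij}\le L^2N^{-1}s^{-4/3},\qquad J^s_{ij}\le L^2N^{-1}s^{-4/3}\quad\text{if }j\notin A_i,\label{between}\\
\max_{t\le T}\Big|\int_0^t\sum_{l\in A_i\setminus\{i\}}F(x_{il})\,dt'\Big|\le CL^2\eta .\label{within}
\end{gather}
\end{lem}
\begin{proof}
By Lemma \ref{transfer}, it suffices to prove these bounds w.o.p.\ for independent systems indexed by sets $A\ni i$ and $A'\ni j$ of size at most $K$. Singletons give the bound on $\bar J^s_{ij}$. Since $E$ is bounded and $\sigma$ is fixed, Lemma \ref{girs} allows us to delete $E$ from these systems. They are then translation invariant.

The average of the Brownian motions in $A'$ is independent of their differences, and it only translates the whole group. So Lemma \ref{occ}(ii) applies to $x_{ij}$ and gives \eqref{between}.

To prove \eqref{within} for $\delta<\frac35$, apply Lemma \ref{girs} with $u$ equal to the forces inside $A$, switched off when some $c_{il}([0,t])$ reaches $1$. The comparison process is free motion. By Lemma \ref{occ}(ii) it satisfies, w.o.p.,
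\[
c_{il}([0,T])\le CL^2N^{-2}\eps^{-10/3}<1,\qquad\int_0^T|F(x_{il})|\,dt\le CL^2N^{-1}\eps^{-4/3}\le CL^2\eta .
\]
Hence w.o.p.\ the switch does not occur, and \eqref{within} follows.

For $\delta\ge\frac35$ we have $\eta=(N\eps)^{-1/2}$. Measure velocity, time and length in the units $\eta$, $\eta^2$ and $\eta^3$. The noise strength is unchanged, the pair potential is bounded by $C$, and the pair force is bounded by $Cb(|x|+b)^{-2}$ with $b=\eps\eta^{-3}$. Lemma \ref{few} of Appendix \ref{appA}, with $y=L^2$, gives \eqref{within}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\kappa=10^{-3}$, and choose $K$ so that $\PP(\A^c)\le N^{-\alpha-1}$. We show that w.o.p.\ $S_i\le CL^6\eta$ for all $i$ on $\A$. Proposition \ref{stab} then gives $\max_ie_i\le CL^6e^{C\sqrt L}\eta\le N^\gamma\eta$.

By \eqref{between}, $\bar J_{ij}\le CL^2\eta$. So Proposition \ref{cons} with $h=L^3\eta$ gives $R_i\le CL^6\eta$. Together with \eqref{within}, the same bound on $\bar J_{ij}$ controls the second term of $S_i$.

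For $s\in\D(s_1)$, each term in \eqref{between} is at most $L^2\eta$. Hence \eqref{count} with $h=Ns^2L^2\eta$ yields
\begin{equation}\label{rowsum}
\sum_{j\notin A_i}\big(J^s_{ij}+\bar J^s_{ij}\big)\le C(s+L^4\eta).
\end{equation}
The positive parts in $S_i$ vanish for $s\ge L^5\eta$. By \eqref{rowsum}, their sum is at most $CL^5\eta$.

The third term of $S_i$ vanishes for $\delta\le\frac12$. For $\delta>\frac12$ we have $|F-F_0|\le|F|\one_{|x|\le s_0}$ and $s_0\le\eta$. By \eqref{rowsum}, the region $s_1\le|x_{ij}|\le s_0$ contributes at most $CL^5\eta$. So does the region $|x_{ij}|\le s_1$ if $\delta\le\frac35$, since then $s_1=\eps$. Finally let $\delta>\frac35$. By \eqref{count2}, at most $CL^2$ particles ever come within $s_1=N^{-3/5}$ of particle $i$. For each of them outside $A_i$, the Cauchy--Schwarz inequality and \eqref{between} give
\[
\int_0^T|F(x_{ij})|\one_{|x_{ij}|\le s_1}\,dt\le C\big(\theta L^2s_1^{2/3}\big)^{1/2}=CLN^{-3/10}\le\eta .\qedhere
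\]
\end{proof}

\section{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}\label{sec4}
Choose $K$ so that $\PP(\A^c)\le N^{-3}$. Let $\mathcal B$ be the event that the union of the clusters of $1$ and $2$ has at least three elements.

\begin{lem}\label{pair}
Let $0\le\phi(x,w)\le N^4$ and $t\in[0,T]$. Then
\[
\EE\big[\one_\A\,\phi(z_1(t)-z_2(t))\big]\le CV^6\int_{|w|\le2V}\phi\,dx\,dw+N^{-10}.
\]
If $\A$ is replaced by $\A\cap\mathcal B$, the first term on the right can be multiplied by $Nq$.
\end{lem}
\begin{proof}
Sum over the possible values $A$ of the union of the two clusters, and apply Lemma \ref{transfer}. We must integrate $\phi$ against $\sQ^A$ over the paths in $\mC^A_t(\{1,2\})$ whose speeds are at most $V$ on $[0,T]$. On these paths, \eqref{decay} bounds the density in \eqref{QM} by
\[
h(x_1(t)),\qquad h(x)=C\sup_{|y-x|\le VT}(1+|y|)^{-3-1/M},\qquad\int h\,dx\le CV^3 .
\]
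Parametrize $\sM^A$ by the state at time $t$. By Lemma \ref{tree}, integration over the particles other than $1$ and $2$ gives $Cq^{|A|-2}$. Integration over $z_1$ at fixed $z_1-z_2$ gives $CV^6$. There are at most $N^{|A|-2}$ sets $A$ of a given size, and $Nq\le1$.
\end{proof}

\subsection{The average error}
Put
\[
Y^s_{ij}=\frac1{N^2s^3}\int_0^T\frac{\one_{|x_{ij}|\le s}}{|v_i-v_j|^2+s^2}\,dt,\qquad
\Sigma=\sum_{s\in\D(\eps_*)}\sum_{i\ne j}Y^s_{ij}.
\]
Lemma \ref{pair} gives $\EE[\one_\A\Sigma]\le CLV^7$. Together with Proposition \ref{cons}, this shows that outside an event of probability $CL/V$, the event $\A$ holds and
\begin{equation}\label{good}
\Sigma\le V^8,\qquad\sum_{i\ne j}\Big(\bar J_{ij}^2+\sum_{s\in\D(s_0)}(\bar J^s_{ij})^2\Big)\le V^2 .
\end{equation}

Let $\mathcal I=\max_{i\ne j}\int_0^T|F(x_{ij})|\,dt$, which is finite. The force on particle $i$ equals $E+g_i+\sum_j(1-\chi_{ij})F(x_{ij})$, and the sum has at most $K$ nonzero terms. So its norm in $L^1(0,T)$ is at most $C+K\mathcal I$. By Lemma \ref{occ}(i), w.o.p.\ $(J^s_{ij})^2\le C(V+\mathcal I)Y^s_{ij}$. Since $\mathcal I\le C+C\sum_{s\in\D(\eps_*)}\max_{i\neq j}J^s_{ij}$, it follows that
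\[
\mathcal I^2\le C+CL(V+\mathcal I)V^8 .
\]
Therefore $\mathcal I\le CLV^8$, and
\begin{equation}\label{ell2}
\sum_{s\in\D(\eps_*)}\sum_{i\ne j}(J^s_{ij})^2\le CLV^{16}.
\end{equation}

We apply Proposition \ref{stab} with $A_i=\{i\}$ and the averaged norm. Proposition \ref{cons} with $h=N^{-1/2}$ and \eqref{good} give $\frac1N\sum_iR_i\le CV^2N^{-1/2}$. For $s\ge s_0$ we have $(J-sL^{-3})_+\le L^3N^{1/2}J^2$. So, by \eqref{good} and \eqref{ell2}, the positive parts contribute at most $CL^4V^{16}N^{-1/2}$. The term with $F-F_0$ is present only if $s_0=N^{-1/2}$. Since $J^s_{ij}\le CV^2NsY^s_{ij}$, it contributes at most
\[
\frac CN\sum_{s\in\D(\eps_*),\,s\le2s_0}\ \sum_{i\ne j}J^s_{ij}\le CV^2s_0\Sigma\le CV^{10}N^{-1/2}.
\]
Hence $\frac1N\sum_ie_i\le N^{-1/2+20\kappa}$ for the system with cut-off $\eps_*$, with probability at least $1-CL/V$.

\subsection{Removal of the cut-off}\label{nocut}
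Let $\eps_*=N^{-1-\kappa}=(NV)^{-1}$. We prove that
\begin{equation}\label{near}
\PP\Big(\A\cap\big\{\min_{t\le T}|x_{12}|\le\eps_*\big\}\Big)\le CL^8N^{-2}V^{-1}.
\end{equation}
Summing over pairs, all distances then exceed $\eps_*$ with probability at least $1-CL^8/V$. On that event the paths solve \eqref{micro} for every cut-off $\eps\le\eps_*$, including $\eps=0$. By uniqueness, this completes the proof of Theorem \ref{thm2}.

On the event in \eqref{near}, the pair spends a time at least $\eps_*/(2V)$ in $\{|x_{12}|\le2\eps_*\}$. By Lemma \ref{pair}, the part of the event inside $\mathcal B$ has probability at most $CV^{10}\eps_*^2Nq\le CN^{-2-1/6}$.

Outside $\mathcal B$, Lemma \ref{transfer} reduces the problem to $\sQ^{\{1,2\}}$, restricted to paths with speeds at most $V$. Write $x=x_{12}$ and $w=v_1-v_2$. The expected time spent in $\{|x|\le1/N\}$ is at most $CV^9N^{-3}$, by the computation in Lemma \ref{pair}. So, after discarding probability $CV^{11}N^{-3}$, we may assume that this time is at most $V^{-2}$ and that $|x(0)|>1/N$. We may also assume that the initial speeds are at most $L$, and that the speed of the center of mass stays below $2L$, since the pair force does not act on it.

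The relative energy $H=\frac14|w|^2+U^{\eps_*}(x)/(N-1)$ satisfies
\[
dH=\tfrac12w\cdot\big(E(t,x_1)-E(t,x_2)\big)dt+3\sigma\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle=\sigma|w|^2dt .
\]
Let $H^*=\max_t|H|$. The potential is bounded by $C$ for $|x|>1/N$. Hence $|H(0)|\le CL^2$ and $\int_0^T|w|^2dt\le C(1+H^*)$. Apply the exponential martingale inequality at the dyadic values of $1+\langle\mathcal M\rangle_T\le N$. It gives $\max_t|\mathcal M|\le L(1+\langle\mathcal M\rangle_T)^{1/2}$ w.o.p. Thus $H^*\le CL^2+CL(1+H^*)^{1/2}$, and so $H^*\le CL^2$.

For fixed $x$, the set $\{w:|H|\le CL^2\}$ has volume at most $CL^2V^{1/2}$, and on it $|w|\le CV^{1/2}$. By \eqref{decay}, the density in \eqref{QM} is at most $C(1+|X(0)|)^{-3-1/M}$, where $X$ is the center of mass. As in Lemma \ref{pair}, integration over the position and velocity of the center of mass therefore gives $CL^6$. So the expected time spent in $\{|x|\le2\eps_*\}$ by the remaining paths is at most $CL^8V^{1/2}\eps_*^3$. A path that reaches $|x|=\eps_*$ spends a time at least $c\,\eps_*V^{-1/2}$ there. The probability of this is thus at most $CL^8V\eps_*^2$, which proves \eqref{near}. \qed

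\begin{proof}[Proof of Corollary \ref{cor}]
Take $\kappa=10^{-3}$.

(i) By Proposition \ref{cluster}, exchangeability and \eqref{near}, outside probability $CN^{-\kappa/2}$ the event $\A$ holds, the first $m$ particles are isolated, and the cut-off $\eps_*$ has no effect. Their paths then equal the processes $\widehat Z^p$ of Lemma \ref{transfer} for $A_p=\{p\}$. Apply Lemma \ref{girs} with $\beta=C\Lambda^2$ and $y=L\sqrt\beta$. It shows that the joint law of these processes is within $CL\Lambda$ of $\sQ^{\{1\}}\otimes\dots\otimes\sQ^{\{m\}}$ in total variation.

(ii) By Lemma \ref{pde}, Theorem \ref{thm2} applies with $\eps=N^{-2}$ and $\sigma=\sigma_N$. With probability tending to one, this particle system coincides with \eqref{IBM}. The last assertion of Lemma \ref{pde} allows us to replace $\bar z_i$ by $\bar z_i^{\,0}$.
\end{proof}

\section{The proofs of Lemma \ref{tree} and Proposition \ref{cluster}}\label{sec5}

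\begin{proof}[Proof of Lemma \ref{tree}]
We use induction on $n=|A\setminus S_0|$, simultaneously for all $A$, $S_0$ and $t$. The case $n=0$ is trivial. Let $n\ge1$.

$\bullet$ \emph{Step 1: the last link.} Take a path in $\mC^A_t(S_0)$, and regard $S_0$ as one vertex. Enlarge $\{t\}$ continuously to the interval in the definition of $\mC^A_t(S_0)$, and stop at the first interval $I$ on which the graph of links is connected. The graph $\{c_{ij}(I)>\theta\}$ is not connected, since otherwise we would have stopped earlier. Join its components by a spanning tree of links. Let $S'$ be a leaf of this tree that does not contain $S_0$, and let $S=A\setminus S'$. The path then belongs to the following event $\mathcal E$:
\begin{quote}
on some interval $I\ni t$, the speeds are at most $V$, the set $S$ is connected to $S_0$ by links within $S$, the set $S'$ is connected by links within $S'$, and some $i\in S$ is linked to some $j\in S'$.
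\end{quote}
Moreover, on the interval just constructed, $c_{ij}(I)\le\theta$ for all $i\in S$ and $j\in S'$. There are boundedly many partitions $(S,S')$, and we fix one.

$\bullet$ \emph{Step 2: decoupling.} Under $\sQ^A_{t,Z}$, the parts of the path before and after time $t$ are driven by two independent Brownian motions, each running away from $t$. Let $u$ consist of the forces between $S$ and $S'$. In each time direction, switch $u$ off when the integral of $|u|^2$ reaches $(2K)^4\theta$. This does not happen inside $I$. Apply Lemma \ref{girs} to the pair of Brownian motions, with $y=1$ and $\beta\le C\theta/\sigma\le N^{-1/10}$. The probability of the paths from Step 1 is at most
\[
e\,\big(\sQ^S_{t,Z_S}\otimes\sQ^{S'}_{t,Z_{S'}}\big)(\mathcal E)+\exp(-N^{1/10}/4).
\]
Linked particles come within distance $1$ of each other. So the states $Z_{A\setminus S_0}$ that can contribute have total volume at most $CV^{6n}$, and the integral of the second term is negligible.

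$\bullet$ \emph{Step 3: the cost of one link.} Let $r_0=N^{-3/5}$, so that $\theta N^2=r_0^{-3}$. If $i$ and $j$ are linked on $I\ni t$ and have speeds at most $V$ there, then
\begin{equation}\label{link}
1\le\one_{|x_{ij}(t)|\le2r_0}+CVr_0^3\int_I\big(|x_{ij}(t')|+r_0\big)^{-4}dt' .
\end{equation}
Indeed, if $|x_{ij}|>r_0$ throughout $I$, this follows from $c_{ij}(I)\ge\theta$. Otherwise, either the indicator equals $1$, or the pair crosses the shell $r_0\le|x|\le2r_0$, which takes a time at least $r_0/(2V)$.

Fix the path of $S$ and integrate over $Z_{S'}$. This produces the measure $\sM^{S'}$. On $\mathcal E$, the path of $S'$ lies in $\mC^{S'}_{t'}(\{j\})$ for every $t'\in I$. Parametrize $\sM^{S'}$ by the state at time $t'$, and use the induction hypothesis with root $j$. For $\phi\ge0$ this gives
\begin{equation}\label{intensity}
\int\phi(x_j(t'))\,\one_{\mC^{S'}_{t'}(\{j\})}\,d\sM^{S'}\le CV^3q^{|S'|-1}\int_{\RR^3}\phi\,dx .
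\end{equation}
By \eqref{link} and \eqref{intensity}, the integral over $S'$ is at most
\[
C(r_0^3+Vr_0^2)V^3q^{|S'|-1}\le Cq^{|S'|}.
\]
On $\mathcal E$, the path of $S$ lies in $\mC^S_t(S_0)$. By the induction hypothesis, the remaining integral over $Z_{S\setminus S_0}$ is at most $Cq^{|S\setminus S_0|}$. This closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cluster}(i) and (ii)]
If $0\le y_p\le b$, then summing over one index at a time gives
\begin{equation}\label{factorial}
\Big(\sum_py_p-mb\Big)_+^m\le\sum_{p_1,\dots,p_m\ \text{distinct}}y_{p_1}\cdots y_{p_m}.
\end{equation}
Take $m=\lceil L^2\rceil$. The cluster of $i$ contributes at most $Kh$ to \eqref{count}. For any other cluster $A$, let $y_A\le Kh$ be its contribution, and let $Y=\sum_Ay_A$. A cluster $A$ is connected on $[0,\tau]$, so for $t\le\tau$ and $j\in A$ its path lies in $\mC^A_t(\{j\})$.

Apply \eqref{factorial}, and sum over the possible values $A_0\ni i$ and $A_1,\dots,A_m$ of the clusters involved. For each choice, use Lemma \ref{transfer} with the functional
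\[
\prod_{p=1}^m\ \sum_{j\in A_p}\int\one_{|x_{ij}(t)|\le s}\,\one_{\mC^{A_p}_t(\{j\})}\,\mu(dt),
\]
which is bounded by $(K|\mu|)^m$. Under the product measure the factors are independent given the path $x_i$. The mean of the $p$th factor is at most $Cs^3|\mu|$ if $|A_p|=1$, because $\rho_t\le M$. If $|A_p|\ge2$ it is at most $Cs^3|\mu|V^3q^{|A_p|-1}$, by \eqref{QM} and \eqref{intensity}. Since $V^3Nq\le1$, the sum over $A_p$ is at most $C_1Ns^3|\mu|$, where $C_1\ge1$ does not depend on $m$. Hence
\[
\EE(Y-mKh)_+^m\le eN^K\big(C_1Ns^3|\mu|\big)^m+N^{K(m+1)}(K|\mu|)^m\exp(-N^{1/200}).
\]
By Markov's inequality, w.o.p.\ $Y\le mKh+eC_1Ns^3|\mu|$. This proves \eqref{count}. For the independent particles, \eqref{count} is Bernstein's inequality, conditionally on $\bar x_i$.

The bounds \eqref{count2} are trivial for $s>1$. For $s\le1$, take a time grid of mesh $s/(2V)$ and apply \eqref{count} with radius $2s$ and $h=1$. For the first bound let $\mu$ be the unit mass at one grid point. For the second let $\mu$ be the counting measure of the grid.

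For (ii), use the same argument with $y_A=|A|\one_{|A|\ge2}$ and without $A_0$. Integrating the root against $f_0$ in Lemma \ref{tree} gives
\begin{equation}\label{conn}
\sQ^A\big(\mC^A_0(\{j\})\big)\le Cq^{|A|-1}.
\end{equation}
So the sum of the means over all $A$ with $2\le|A|\le K$ is at most $CN^2q$. This is much larger than $mK$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cluster}(iii)]
We bound the probability that (a), (b) or (c) holds at time $\tau$.

$\bullet$ \emph{Step 1: the size of the clusters.} If (a) holds, add linked clusters one at a time. This produces a union of clusters $A$ that is connected on $[0,\tau]$ and has $K<|A|\le2K$. By Lemma \ref{transfer} and \eqref{conn}, the probability of this is at most $CN(Nq)^K$. Since $Nq\le N^{-1/6}$, this is below $N^{-\alpha-1}$ for a suitable $K$.

$\bullet$ \emph{Step 2: the speeds.} Under $\sQ^A$ with $|A|\le K$, let $H$ be the kinetic energy plus the pair potentials plus $C_0V$. Choose $C_0$ so that $H\ge1+\frac12\sum_{i\in A}|v_i|^2$. By It\^o's formula, $\sqrt H$ has a bounded drift and a bounded diffusion coefficient. So w.o.p.\ all speeds are at most $C(V^{1/2}+L)<V$ on $[0,T]$. By Lemma \ref{transfer}, w.o.p.\ (b) does not hold at time $\tau$.

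$\bullet$ \emph{Step 3: the outside force.} Let $r_1=N^{-1/20}$, $r_2=N^{-19/40}$ and $F_1=k^{r_1}/(N-1)$. For $t\le\tau$ write
\begin{align*}
g_i={}&\sum_{j\ne i}\chi_{ij}F(x_{ij})\one_{|x_{ij}|\le r_2}
+\sum_{j\ne i}\big[\chi_{ij}F(x_{ij})\one_{|x_{ij}|>r_2}-F_1(x_{ij})\big]\\
&+\sum_{j\ne i}\big[F_1(x_i-x_j)-F_1(x_i-\bar x_j)\big]
+\Big[\sum_{j\ne i}F_1(x_i-\bar x_j)-E(t,x_i)\Big]
=:\mathcal I_1+\mathcal I_2+\mathcal I_3+\mathcal I_4 .
\end{align*}
The following estimates hold w.o.p.

By \eqref{count2}, at most $CNr_2^2V$ particles contribute to $\mathcal I_1$. Each term has $L^2$ norm at most $\sqrt\theta$, so $\|\mathcal I_1\|_{L^2(0,\tau)}\le CVN^{-1/20}$.

In $\mathcal I_2$, the terms with $|x_{ij}|>r_1$ vanish unless $j$ is in the cluster of $i$. The remaining terms are bounded by $CN^{-1}(|x_{ij}|+r_2)^{-2}$. By \eqref{count2},
\[
|\mathcal I_2|\le\frac{CK}{Nr_1^2}+C\sum_{s\in\D(r_2),\,s\le2r_1}\frac{Ns^3+L^2}{Ns^2}\le CL^2N^{-1/20}.
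\]

For $\mathcal I_4$, condition on $x_i(0)$. Apply Hoeffding's inequality on a grid of mesh $N^{-2}$ in $[0,T]\times\{|x-x_i(0)|\le VT\}$. It shows that $\sum_{j\ne i}F_1(x-\bar x_j(t))$ differs from $k^{r_1}*\rho_t(x)$ by at most $r_1$ on the grid. Both functions are Lipschitz with constant $N$, and $x_i$ stays in this ball up to time $\tau$. With \eqref{lip3} we get $|\mathcal I_4|\le Cr_1$.

Let $D(t)$ be the maximum of $|x_j(t)-\bar x_j(t)|$ over the isolated particles. By (ii), the other particles contribute at most $CNq\,r_1^{-2}\le N^{-1/20}$ to $\mathcal I_3$. For the isolated ones we use \eqref{lip1}. By \eqref{count2},
\[
\frac1N\sum_j\big(\ell_{r_1}(x_i-x_j)+\ell_{r_1}(x_i-\bar x_j)\big)\le CL .
\]
For the second summand, note that a ball of radius $s$ containing some $\bar x_l$ lies in the ball of radius $2s$ around $\bar x_l$. Therefore $|\mathcal I_3|\le N^{-1/20}+CLD(t)$. Altogether, for all $i$,
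\begin{equation}\label{gbound}
|g_i(t)|\le G_i(t)+CLD(t),\qquad\|G_i\|_{L^2(0,\tau)}\le CVN^{-1/20}.
\end{equation}

On $[0,\tau]$, the force on an isolated particle is exactly $E(t,x_i)+g_i$. Integrate twice, and use Lemma \ref{lip} with $r=1/N$. This gives
\[
D(t)\le CVN^{-1/20}+CL\int_0^t(t-t')D(t')\,dt',\qquad t\le\tau .
\]
Hence $D\le CVN^{-1/20}e^{C\sqrt L}$. By \eqref{gbound}, $\|g_i\|_{L^2(0,\tau)}\le V^2N^{-1/20}<\Lambda$ for all $i$. So w.o.p.\ (c) does not hold at time $\tau$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}
We return to the original cut-off $\eps$.

$\bullet$ \emph{The average error.} The pair forces cancel in the total momentum. As long as the solution exists,
\[
\sum_i(v_i-\bar v_i)(t)=-\sum_i\xi_i,\qquad\xi_i=\int_0^tE(t',\bar x_i(t'))\,dt' .
\]
The $\xi_i$ are i.i.d.\ and bounded. They are centered because $k^\eps$ is odd. We have $\EE|\bar x_1(t')-\bar x_1(0)|\le Ct'$, so comparison with the kernel $k^{\max\{r,\eps\}}$ gives $\|E(t')-E(0)\|_\infty\le C(r+r^{-3}t')$. Taking $r=t^{1/4}$ here and in Lemma \ref{lip}, we obtain
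\[
\EE|\xi_1|\ge t\int|k*\rho_0|\,\rho_0\,dx-C\eps t-Ct^{5/4}.
\]
The integral is positive. Indeed $k*\rho_0\in W^{1,2}_{\rm loc}$, so its divergence $4\pi a\rho_0$ vanishes almost everywhere on its zero set. Thus $\EE|\xi_1|\ge c$ for a small fixed $t$ and large $N$. The Berry--Esseen theorem gives the first bound. For $\delta\le\frac38$ the second bound follows from it.

$\bullet$ \emph{The maximal error for $\delta>\frac38$.} Put
\[
r=\max\{\eps,1/N\},\qquad t_0=\min\{r^{2/3},(Nr^3)^{1/2}\},\qquad\eta=\frac{t_0}{Nr^2}=N^{-\lambda(\delta)}.
\]
Then $t_0\eta\le r$. Fix a unit vector $\mathbf n$, and require that
\[
|x_{12}(0)-10r\mathbf n|\le\frac r4,\qquad|v_1(0)-v_2(0)|\le r,\qquad
\max_{t\le t_0}\sqrt{2\sigma}\,|B_i|\le\frac r{8t_0}\quad(i=1,2).
\]
The autocorrelation of $f_0\in L^2$ is continuous and positive at the origin, and $r/t_0\ge t_0^{1/2}$. So this event has probability at least $cr^6$. On it, Lemma \ref{lip} gives $|\bar x_{12}-10r\mathbf n|\le r$ on $[0,t_0]$. We also require that
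\[
\min_{j\ge3}\min_{t\le t_0}|\bar x_{1j}|\ge40r,\qquad\frac1N\sum_{j\ge3}\int_0^{t_0}\ell_r(\bar x_{1j})\,dt\le L^2t_0 .
\]
Condition on the first two paths. The second requirement fails with probability at most $C/L$, by \eqref{lip3}. The mean-field speeds are at most $L$ w.o.p., so a time grid of mesh $r/L$ shows that the first fails with probability at most $CLNr^{8/3}+o(1)=o(1)$. Hence all the requirements hold with probability at least $cr^6\ge N^{-7}$.

Suppose that on this event $\max_ie_i\le c_0\eta$ with $c_0\le\frac12$. Then $|x_i-\bar x_i|\le r/2$ on $[0,t_0]$ for all $i$. In particular $|x_{12}-10r\mathbf n|\le2r$. So, during $[0,t_0]$, the mutual force changes $(v_1-v_2)\cdot\mathbf n$ by at least $c_1\eta$ in absolute value, where $c_1>0$ depends only on $a$. The forces that a particle $j\ge3$ exerts on particles $1$ and $2$ differ by at most $CrN^{-1}\ell_r(\bar x_{1j})$. Also $|E(t,\bar x_1)-E(t,\bar x_2)|\le CLr$. Therefore
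\[
2c_0\eta\ge e_1+e_2\ge c_1\eta-CL^2rt_0=(c_1-CL^2Nr^3)\,\eta .
\]
Since $L^2Nr^3\to0$, this is impossible if $c_0<c_1/2$ and $N$ is large. \qed

\appendix
\section{The impulse inside a small group}\label{appA}

\begin{lem}\label{few}
Let $G=-\nabla U$ be Lipschitz, with $U$ even, $|U|\le C_0$ and $|G(x)|\le C_0b(|x|+b)^{-2}$ for some $b>0$. Let $n$ particles solve
\[
dx_i=v_i\,dt,\qquad dv_i=\sum_{j\ne i}G(x_{ij})\,dt+\sqrt{2\sigma}\,dB_i,
\]
and put $P_i(t)=\int_0^t\sum_{j\ne i}G(x_{ij})\,dt'$. There is $C=C(n,\sigma,C_0)$ such that, for every initial state and every $y>0$,
\[
\PP\Big(\max_i\sup_{t\ge0}|P_i(t)|>y\Big)\le Ce^{-y/C}.
\]
\end{lem}
\begin{proof}
By the strong Markov property it suffices to find $C_1$ such that $\max_i\sup_t|P_i|\le C_1$ with probability at least $\frac12$, from every initial state. We use the following observation. If $(v_i-v_j)\cdot\mathbf n\ge w>0$ on an interval $I$, for a fixed unit vector $\mathbf n$, then
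\begin{equation}\label{ballistic}
\int_I|G(x_{ij})|\,dt\le\frac{C_0}w\int_\RR\frac{b\,dx}{(|x|+b)^2}=\frac{2C_0}w .
\end{equation}

$\bullet$ \emph{Step 1: separated velocities.} Suppose that the initial velocities differ pairwise by at least a large constant $D_0$. For a given pair, let $\tilde w$ be the relative velocity in the absence of forces, which is a Brownian motion. Put $T_0=0$, and let $T_{l+1}$ be the first time after $T_l$ at which $|\tilde w-\tilde w(T_l)|=|\tilde w(T_l)|/4$.

The ratios $|\tilde w(T_{l+1})|/|\tilde w(T_l)|$ are i.i.d. Their inverses have mean $1$, because $|w|^{-1}$ is harmonic. By Jensen's inequality their inverse square roots have mean less than $1$. Hence $\EE\sum_l|\tilde w(T_l)|^{-1/2}\le CD_0^{-1/2}$. So, with probability at least $\frac34$, every pair satisfies $\sum_l|\tilde w(T_l)|^{-1}\le C/D_0\le\frac18$. In particular $T_l\to\infty$.

On this event, as long as all $|P_i|\le1$, the bound \eqref{ballistic} applies on $[T_l,T_{l+1}]$ with $w=|\tilde w(T_l)|/2$. It gives $|P_i|\le C/D_0<1$. By continuity, $|P_i|\le1$ for all times.

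$\bullet$ \emph{Step 2: the noise separates the velocities.} Let $\nu(D)$ be the number of components of the graph that joins $i$ and $j$ when $|v_i-v_j|\le D$. We prove the following by induction on $p\le n$. Given $D\ge1$ and $\epsilon>0$, there is a constant $C_2$ such that, from every initial state, with probability at least $1-\epsilon$ the system reaches $\nu(D)\ge p$ at a finite stopping time, and $|P_i|\le C_2$ until then. The case $p=n$, $D=D_0$, $\epsilon=\frac14$, followed by Step 1, proves the lemma.

The case $p=1$ is trivial. To pass from $p<n$ to $p+1$, first reach $\nu(R)\ge p$ for a large $R$, and restart the clock. If $\nu(D)>p$ we are done. Otherwise the components for $D$ and for $R$ coincide. So there are $p$ groups, each of diameter at most $nD$ in velocity, at mutual distance more than $R$. One of them, $S$, has at least two particles.

Let $\zeta$ be the first time at which some group has diameter $2nD$. Let $\zeta'$ be the first time at which some $\sqrt{2\sigma}|B_i|$ equals $R/20$. Put $\zeta^*=\min\{\zeta,\zeta',t_1\}$, with $t_1$ to be chosen. Internal forces do not change the mean velocity of a group. So, before $\zeta^*$, and as long as $\int|G(x_{ij})|\,dt\le1$ for all pairs in different groups, each velocity moves by at most
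\[
3nD+R/20+n\le R/10 .
\]
Then \eqref{ballistic} bounds those integrals by $4C_0/R<1$. By continuity these bounds hold up to $\zeta^*$, and $|P_i|\le R$ until then. If $\zeta^*=\zeta$, the groups are still separated and one of them has split, so $\nu(D)>p$.

It remains to show that $\zeta^*=\zeta$ is likely. Let $v_S$ be the mean velocity of $S$. The internal energy
\[
H=\frac12\sum_{i\in S}|v_i-v_S|^2+\sum_{\{i,j\}\subset S}U(x_{ij})
\]
satisfies $|H|\le CD^2$ up to $\zeta^*$. By It\^o's formula, its increment is the sum of $3\sigma(|S|-1)t$, a martingale, and the work of the other groups. That work is at most $CD$. Hence $\EE\zeta^*\le CD^2$, with $C$ independent of $R$ and $t_1$. Choose $t_1$ so large that $\PP(\zeta^*=t_1)\le\epsilon/3$. Then choose $R$ so large that $\PP(\zeta'\le t_1)\le\epsilon/3$, and use the induction hypothesis with $\epsilon/3$.
\end{proof}

\section{Proof of Lemma \ref{pde}}\label{appB}
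The argument is in the spirit of Loeper \cite{Loe}. For $\eps>0$ the kernel is bounded and Lipschitz, so \eqref{mean} has a global solution \cite{Szn}. Let $E^0$ be the field for the parameters $(0,\sigma_0)$, and put $b=1+\sup_t\|E^0(t)\|_\infty$. Let $t_1\le T$ be maximal such that $\|E(t)\|_\infty\le b$ on $[0,t_1]$. For small $\eps$ we have $t_1>0$. Since the flow preserves Lebesgue measure, for $t\le t_1$,
\[
f_t(x,v)\le M\,\EE\exp\Big(-\frac1M\big(|v|-bT-\sqrt{2\sigma}\,|B(t)|\big)_+^2\Big).
\]
Hence $\rho_t\le C$ on $[0,t_1]$, uniformly in the parameters.

Put $y(t)=\EE\max_{t'\le t}|\bar x_1-\bar x_1^0|$ and $r=\eps+|\sqrt\sigma-\sqrt{\sigma_0}|$. Replace both kernels by $k^r$, and apply \eqref{lip1} and \eqref{lip3} to two independent copies of the coupled trajectories. This gives
\[
\EE|E(t,\bar x_1)-E^0(t,\bar x_1^0)|\le C\big(r+|\log r|\,y(t)\big).
\]
So $y(t)\le Cr+C|\log r|\int_0^t(t-t')y(t')\,dt'$, and $y\le Cr\exp(C\sqrt{|\log r|})\to0$. The velocities converge as well. Finally, $\|E(t)-E^0(t)\|_\infty\le C(r'+r'^{-3}y)$ with $r'=\eps+y^{1/4}$, and this tends to zero. Therefore $t_1=T$ for small $r$. \qed

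\begin{thebibliography}{99}
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella. Cluster expansion for a dilute hard sphere gas dynamics. \emph{J. Math. Phys.} 63, 2022.
\bibitem{BP} N. Boers and P. Pickl. On mean field limits for dynamical systems. \emph{J. Stat. Phys.} 164:1--16, 2016.
\bibitem{Bou} F. Bouchut. Existence and uniqueness of a global smooth solution for the Vlasov--Poisson--Fokker--Planck system in three dimensions. \emph{J. Funct. Anal.} 111:239--258, 1993.
\bibitem{BH} W. Braun and K. Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56:101--113, 1977.
\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions. Preprint, 2024.
\bibitem{BJS} D. Bresch, P.-E. Jabin and J. Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. \emph{Anal. PDE} 18:1037--1064, 2025.
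\bibitem{CCS} J. A. Carrillo, Y.-P. Choi and S. Salem. Propagation of chaos for the VPFP equation with a polynomial cut-off. arXiv:1802.01929.
\bibitem{CJPW} L. Chen, J. Jung, P. Pickl and Z. Wang. On the mean-field limit of Vlasov--Poisson--Fokker--Planck equations. arXiv:2505.13038.
\bibitem{Dob} R. L. Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13:115--123, 1979.
\bibitem{DJ} M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.
\bibitem{FP} M. Feistl-Held and P. Pickl. On the mean-field limit for the Vlasov--Poisson system. arXiv:2504.01471.
\bibitem{FW} X. Feng and Z. Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.
\bibitem{Gra} P. Gra\ss. \emph{Microscopic derivation of Vlasov equations with singular potentials}. PhD thesis, LMU Munich, 2019.
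\bibitem{HZZ} Z. Hao, X. Zhang and X. Zhao. Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels. arXiv:2607.13379.
\bibitem{HJ} M. Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48:891--940, 2015.
\bibitem{HLP} H. Huang, J.-G. Liu and P. Pickl. On the mean-field limit for the Vlasov--Poisson--Fokker--Planck system. \emph{J. Stat. Phys.} 181, 2020. arXiv:1804.07002.
\bibitem{JTT} J.-F. Jabir, D. Talay and M. Toma\v sevi\'c. Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing. \emph{Electron. Commun. Probab.} 23, 2018.
\bibitem{JW1} N. Jiang and J. Wu. Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems. arXiv:2609.23709.
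\bibitem{JW2} N. Jiang and J. Wu. Quantitative propagation of chaos on arbitrary finite time intervals for the three-dimensional repulsive Vlasov--Poisson--Fokker--Planck equation. arXiv:2610.40422.
\bibitem{LP} D. Lazarovici and P. Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 225:1201--1231, 2017.
\bibitem{LPe} P.-L. Lions and B. Perthame. Lemmes de moments, de moyenne et de dispersion. \emph{C. R. Acad. Sci. Paris S\'er. I} 314:801--806, 1992.
\bibitem{Loe} G. Loeper. Uniqueness of the solution to the Vlasov--Poisson system with bounded density. \emph{J. Math. Pures Appl.} 86:68--79, 2006.
\bibitem{NN} P. T. Nam and T. T. Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.
\bibitem{Pfa} K. Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations} 95:281--303, 1992.
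\bibitem{PS} M. Pulvirenti and C. Simeoni. $L^\infty$-estimates for the Vlasov--Poisson--Fokker--Planck equation. \emph{Math. Methods Appl. Sci.} 23:923--935, 2000.
\bibitem{Sin} Ya. G. Sinai. Construction of a cluster dynamics for the dynamical systems of statistical mechanics. \emph{Vestnik Moskov. Univ. Ser. I Mat. Meh.} 29, 1974.
\bibitem{Szn} A.-S. Sznitman. Topics in propagation of chaos. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, Lecture Notes in Math. 1464, Springer, 1991.
\end{thebibliography}
\end{document}
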